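\documentclass[twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newcommand{\BA}{\mathbb A}\newcommand{\BC}{\mathbb C}\newcommand{\BO}{\mathbb O}
\newcommand{\CP}{\mathcal P}\newcommand{\CE}{\mathcal E}\newcommand{\CR}{\mathcal R}
\newcommand{\CM}{\mathcal M}\newcommand{\sH}{\mathscr H}\newcommand{\sJ}{\mathsf J}
\newcommand{\G}{\mathrm G}\newcommand{\GL}{\mathrm{GL}}\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\GSp}{\mathrm{GSp}}\newcommand{\PGSp}{\mathrm{PGSp}}
\newcommand{\Spin}{\mathrm{Spin}}\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\FJ}{\mathrm{FJ}}\newcommand{\LQ}{\mathrm{LQ}}
\newcommand{\ov}{\overline}\newcommand{\ve}{\varepsilon}\newcommand{\half}{\tfrac12}
\newcommand{\pair}[1]{\langle #1\rangle}
\theoremstyle{plain}
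\newtheorem{thm}{Theorem}[section]\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[Fourier-Jacobi periods on $\G_2$]{Fourier-Jacobi periods on $\G_2$ and central values of $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of the global Gan-Gross-Prasad conjecture for the split exceptional group $\G_2$ over totally real fields. Take a generic cuspidal representation of $\G_2$ which does not come from $\PGL_3$, and a cuspidal representation of $\PGL_2$. Their tensor product $L$-function, of degree $14$, is nonzero at the center if and only if the Fourier-Jacobi period on $\G_2\times\Mp_2$ is nonzero on the associated near equivalence class.
\end{abstract}

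\maketitle

\section{Introduction}

Bessel and Fourier-Jacobi models of classical groups owe much of their importance to the global Gan-Gross-Prasad conjecture \cite{GGP}, which predicts that the corresponding periods of cusp forms detect the non-vanishing of central $L$-values. For unitary groups this is now a theorem (see \cite{BPCZ,BLX}). For orthogonal and symplectic groups, a nonzero period is known to force a nonzero central value \cite{GJR,Ya,JZ,Ha}. The converse is harder. For Bessel periods, Jiang and Zhang \cite{JZ} derive it from a conjecture on Fourier coefficients of residual representations; see \cite{Yan,MaW} for recent progress.

Liu and Zhang \cite{LZ} singled out a Fourier-Jacobi model for $\G_2$, conjectured its uniqueness over local fields, and proved a multiplicity one theorem over finite fields. The global integral behind this model has been studied when one of its two automorphic forms is an Eisenstein series \cite{Gi,Zh}, and the local model for principal series is used in \cite{GS3}. The comparison with classical groups raises a further question: what does the integral of two cusp forms measure? Relative Langlands duality \cite{BZSV} matches the model with the odd part $\BC^7\otimes\BC^2$ of the Lie superalgebra $G(3)$ (see \cite{FU}), so one expects the central value of an $L$-function of degree $14$. We know of no earlier result on this expectation in either direction.

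Let $F$ be a totally real field with adele ring $\BA$, and fix a non-trivial character $\psi$ of $F\backslash\BA$. Write $[H]=H(F)\backslash H(\BA)$. Let $\alpha$ (short) and $\beta$ (long) be the simple roots of $\G_2$, and let $P=MV$ be the maximal parabolic subgroup whose Levi factor $M\cong\GL_2$ contains $\beta$. Put $J=\SL_2\ltimes V$, and let $V_1$ be the product of the root groups of $3\alpha+\beta$ and $3\alpha+2\beta$. Then $J/V_1$ is the Jacobi group $\SL_2\ltimes\sH$, with $\sH$ the Heisenberg group of dimension $3$. Given a cusp form $\varphi$ on $\G_2(\BA)$, a genuine cusp form $f$ on the metaplectic group $\Mp_2(\BA)$, and a theta series $\theta_\phi$ in the Weil representation $\omega_\psi$ of the Jacobi group, the \emph{Fourier-Jacobi period} is
\begin{equation}\label{period}
\CP(\varphi,f,\phi)=\int_{[J]}\varphi(j)\,f(j)\,\ov{\theta_\phi(j)}\,dj .
\end{equation}
If it is nonzero on $\pi\otimes\sigma$, it gives nonzero elements of the spaces $\Hom_J(\pi_v,\sigma_v^\vee\otimes\omega_{\psi_v})$ of \cite{LZ}.

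Call an isobaric representation $\Pi=\Pi_1\boxplus\dots\boxplus\Pi_r$ of $\GL_7(\BA)$ \emph{elliptic} if its central character is trivial and the $\Pi_i$ are distinct cuspidal representations of orthogonal type. By \cite{GRS2,CKPSS}, a globally generic cuspidal representation $\pi$ of $\G_2(\BA)$ has a weak transfer $\Pi$ to $\GL_7$, and $\Pi$ is elliptic unless $\pi$ is a theta lift from $\PGL_3$. A cuspidal representation $\tau$ of $\PGL_2(\BA)$ has a Waldspurger packet on $\Mp_2$, whose local members $\sigma_v^\pm$ are labelled using $\psi$ (Section \ref{packets}). Put
\[
\epsilon_v=\epsilon(\half,\Pi_v\times\tau_v)\,\epsilon(\half,\tau_v)\in\{\pm1\},\qquad
\sigma(\Pi,\tau)=\otimes_v\,\sigma_v^{\epsilon_v}.
\]
Our main result is the following.

\begin{thmA}[Theorem \ref{main}]
Let $\pi$ be a globally generic cuspidal representation of $\G_2(\BA)$ whose transfer $\Pi$ is elliptic. Let $\tau$ be a cuspidal representation of $\PGL_2(\BA)$, and let $\sigma$ be a cuspidal member of its Waldspurger packet. The following are equivalent:
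\begin{enumerate}
\item $\CP$ is nonzero on $\pi'\otimes\sigma$ for some cuspidal $\pi'$ nearly equivalent to $\pi$;
\item $L(\half,\Pi\times\tau)\ne0$ and $\sigma\cong\sigma(\Pi,\tau)$.
\end{enumerate}
In particular, $L(\half,\Pi\times\tau)\neq0$ if and only if $\CP$ is nonzero on some pair in the near equivalence class.
\end{thmA}

There is no local hypothesis, the Ramanujan conjecture is not assumed, and $\pi'$ need not be generic. The link with classical groups is the next theorem. Here $\Theta(\pi)$ is the exceptional theta lift of $\pi$ to $\PGSp_6$.

\begin{thmB}[Theorem \ref{transfer}]
Let $\pi$ and $\sigma$ be arbitrary cuspidal representations of $\G_2(\BA)$ and $\Mp_2(\BA)$, with $\sigma$ genuine. Then $\CP$ is nonzero on $\pi\otimes\sigma$ if and only if the Fourier-Jacobi period for $\Sp_6\times\Mp_2$ is nonzero on $\Theta(\pi)|_{\Sp_6}\otimes\sigma$.
\end{thmB}

Theorem B comes from an exact identity between the two periods. It is proved by unfolding, in the manner of the Whittaker computation in \cite{GRS2}. Together with a theorem of Haan \cite{Ha}, it gives $(1)\Rightarrow(2)$.

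For the converse we first produce a nonzero period on $\Sp_6\times\Mp_2$ (Theorem \ref{sp6}). We did not find this in the literature, so we prove the case we need. Instead of showing directly that a given residual representation of $\Sp_{10}$ has a large Fourier coefficient, we construct a representation with such a coefficient by descent from $\Mp_{20}$, and then show that it is residual. Descent is due to Ginzburg, Rallis and Soudry \cite{GRS4}, and iterated descents of residual representations appear in \cite{GJS}. To return to $\G_2$ we combine theorems of Xu \cite{Xu} and Gan-Savin \cite{GS2}, as is done for another purpose in \cite{GS4}.

We do not treat the lifts from $\PGL_3$, and we do not obtain an Ichino-Ikeda formula. Theorem A uses Arthur's classification for symplectic groups \cite{Ar,AGIKMS} and inherits its hypotheses. Theorem B does not use it.

Here is the plan. Section 2 reviews the results we quote for $\Mp_2$ and $\Sp_{2m}$. Section 3 contains the preparations for Theorem \ref{sp6}, which is proved in Section 4. We turn to $\G_2$ and Theorem B in Section 5, and complete the proof of Theorem A in Section 6.

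\section{Review of automorphic representations of $\Mp_2$ and $\Sp_{2m}$}

Throughout, $\psi_a(x)=\psi(ax)$, $\nu=|\det|$, and $S_d$ is the irreducible representation of $\SL_2(\BC)$ of dimension $d$. Automorphic representations consist of smooth vectors, and global $L$-functions are complete. Normalized induction is written with $\times$ and $\rtimes$. A local representation of $\GL_n$ and its parameter have the same name. We fix $\Pi$ elliptic and $\tau$ cuspidal on $\PGL_2$.

\subsection{Fourier-Jacobi coefficients}
Let $\Sp_{2m}$ act on a space with symplectic basis $e_{\pm1},\dots,e_{\pm m}$, so that its roots are $\pm\ve_i\pm\ve_j$ and $\pm2\ve_i$. For $1\le k\le m$, let $U_k$ be the unipotent radical of the stabilizer of the flag spanned successively by $e_1,\dots,e_k$. Put $R_k=U_k\rtimes\Sp_{2m-2k}$. The roots $\ve_k\pm\ve_j$ $(j>k)$ and $2\ve_k$ span a Heisenberg quotient of $U_k$. Let $\omega_{k,a}$ be its Weil representation with central character $\psi_a$, extended to the double cover of $R_k$ and twisted by $\psi(u_{1,2}+\dots+u_{k-1,k})$. Omitting the roots $\ve_k\pm\ve_j$ $(j>k)$ from $U_k$ gives a normal subgroup $U_k^0$ of $R_k$. It acts on $\omega_{k,a}$ by a character, which is non-trivial exactly on the root groups of
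\begin{equation}\label{roots}
\ve_1-\ve_2,\ \dots,\ \ve_{k-1}-\ve_k,\ 2\ve_k .
\end{equation}
For a function $\Phi$ on $[\Sp_{2m}]$ or $[\Mp_{2m}]$ and a theta series $\theta_\phi$ in $\omega_{k,a}$, set
\[
\FJ_{k,a}(\Phi)(h)=\int_{[U_k]}\Phi(uh)\ov{\theta_\phi(uh)}\,du,\qquad h\in\Mp_{2m-2k}(\BA).
\]
At a finite place this factors through the exact functor $\FJ_{k,a}(I)=(I\otimes\ov\omega_{k,a})_{U_k}$. The period for $\Sp_{2m}\times\Mp_2$ is
\[
\CP(\Phi,f,\phi)=\int_{[\SL_2]}\FJ_{m-1,1}(\Phi)(h)f(h)\,dh .
\]
It converges if $f$ is cuspidal and $\Phi$ has moderate growth.

Let $\gamma_\psi$ be the genuine character for which the Siegel Levi subgroup acts in the Schr\"odinger model by $\gamma_\psi(\det g)\nu(g)^{1/2}\phi(xg)$. Then $\gamma_{\psi_{-1}}=\gamma_\psi^{-1}$. We use $\gamma_\psi$ to normalize Satake parameters of genuine representations. The even Weil representation $\omega_\psi^+$ of $\Mp_2(F_v)$ has parameter $\nu^{1/2}\oplus\nu^{-1/2}$. Its $\psi_a$-Whittaker quotient is a line if $a$ is a square, and is zero otherwise.

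\subsection{Fourier coefficients attached to nilpotent elements}
Write $[2k]_a$ for the nilpotent Jordan block of size $2k$ which defines the character of $U_k^0$ above. For this block $\xi$, the quadratic form $q_\xi(w)=\pair{\xi w,w}$, modulo its radical, is Witt equivalent to $\pair{ca}$, where $c$ depends only on conventions. We use three facts about an irreducible automorphic representation of $\Sp_{2m}(\BA)$ or $\Mp_{2m}(\BA)$.
\begin{itemize}
\item[(F1)] Suppose it has a nonzero coefficient along the maximal unipotent subgroup, for the possibly degenerate character defined by $\xi$. Then it has a nonzero Fourier coefficient attached to $\xi$ (\cite[Theorem C]{GGS}; see \cite{GGKPS} for covers).
\item[(F2)] Suppose it is genuine and has a nonzero coefficient attached to $\xi=[2k+1,2k+1]\oplus\xi_1$, where all blocks of $\xi_1$ are smaller than $2k+1$. Then it has one attached to $\xi+\xi'$, for some nonzero nilpotent $\xi'$ in the $\mathfrak{sl}_2$ which acts on the multiplicity space of the two odd blocks \cite{JLS}.
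\item[(F3)] Suppose it has a nonzero coefficient attached to $[2k]_a\oplus\xi_1$, where no block of $\xi_1$ is larger than $2k$. Then some $\FJ_{k,a}(\Phi)$ has a nonzero coefficient attached to $\xi_1$ (\cite[Lemma 2.6]{GRS3}, \cite[\S3]{JL}).
\end{itemize}

\subsection{Packets}\label{packets}
By Waldspurger \cite{Wa}, the local packet of $\tau_v$ is $\{\sigma_v^+,\sigma_v^-\}$ if $\tau_v$ is square integrable, and $\{\sigma_v^+\}$ otherwise. For each $b\in F_v^\times$, exactly one member has a $\psi_b$-Whittaker model, and for $b=1$ it is $\sigma_v^+$. The cusp forms with Satake parameters $\tau$ are the sum, with multiplicity one, of the $\otimes\sigma_v^{\eta_v}$ with $\prod\eta_v=\epsilon(\half,\tau)$. Note that $\epsilon_v=1$ when $\tau_v$ is not square integrable.

Put $\Psi=(\tau\boxtimes S_2)\boxplus\Pi$. Then $\Pi$ and $\Psi$ are discrete Arthur parameters for $\Sp_6$ and $\Sp_{10}$. Let $L^2_\Pi$ and $L^2_\Psi$ be the parts of the discrete spectra with these Satake parameters. They are described by the multiplicity formula \cite[Theorem 1.5.2]{Ar}. Each has a single infinitesimal character, a single central character, and finitely many constituents of a given level. The space $L^2_\Pi$ is multiplicity free. The sign character of $\Psi$ is a product of root numbers $\epsilon(\half,\Pi_i\times\tau)$.

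The exponents of $\Pi_v$ and $\tau_v$ lie in $(-\half,\half)$, and every $\Sigma_v$ in the packet of $\Pi_v$ is an irreducible standard module. Let $\LQ(\Sigma_v)$ be the Langlands quotient of $\tau_v\nu^{1/2}\rtimes\Sigma_v$. It occurs exactly once in the Arthur packet of $\Psi_v$, and its character of the component group is inflated from that of $\Sigma_v$ \cite[Proposition 7.4.1]{Ar}.

\subsection{Known cases of the Gan-Gross-Prasad conjectures}
We quote two results.
\begin{itemize}
\item[(G1)] Let $\tau_v$ be square integrable, and let $\Sigma_v$ lie in the packet of a generic parameter $\phi_v$ of $\Sp_{2m}(F_v)$. If $\Hom_{R_{m-1}}(\Sigma_v\otimes\sigma_v^\eta\otimes\ov\omega_{m-1,1},\BC)\ne0$, then $\eta=\epsilon(\half,(\phi_v\oplus1)\otimes\tau_v)$. This is part of the local conjecture \cite{GGP}, proved in \cite{At} for finite $v$ and in \cite{Ch,CCZ} for real $v$.
\item[(G2)] If $\Sigma\subset L^2_\Pi$, $\sigma$ is cuspidal in the packet of $\tau$, and $\CP$ is nonzero on $\Sigma\otimes\sigma$, then $L(\half,\Pi\times\tau)\ne0$ \cite[Theorem 4]{Ha}.
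\end{itemize}

\section{Certain residual representations and their Fourier-Jacobi coefficients}

At an unramified place write $\tau_v=\mu\oplus\mu^{-1}$ and $\Pi_v=1\oplus\bigoplus_{i=1}^3(\chi_i\oplus\chi_i^{-1})$. Put
\[
I_v=\mu({\det}_2)\times\chi_1\times\chi_2\times\chi_3\rtimes1 .
\]
This representation of $\Sp_{10}(F_v)$ has Satake parameter $\Psi_v$.

\subsection{Satake parameters and constant terms}
We say that a function on $[H]$ \emph{has parameter} $c=(c_v)$ if it is smooth, has uniform moderate growth, and for almost all $v$ is a spherical Hecke eigenfunction with Satake parameter $c_v$.

\begin{lem}\label{hecke}
{\rm(1)} A function on $[\Sp_6]$ or $[\G_2]$ with parameter $\Pi$ is cuspidal. So is a genuine function on $[\Mp_2]$ with parameter $\tau$.

{\rm(2)} Let $\Phi$ be a $K_\infty$-finite function on $[\Sp_{10}]$ with parameter $\Psi$. Suppose that, for some unramified $v$, every irreducible subquotient of the $\Sp_{10}(F_v)$-module generated by $\Phi$ occurs in $I_v$. Then $\Phi\in L^2_\Psi$.
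\end{lem}

\begin{proof}
Let $\Phi$ have parameter $c$. Let $Q$ be a proper parabolic subgroup with Levi factor $M_Q$, and let $A$ be the connected real split center of $M_Q$. Consider the component of the constant term $\Phi_Q$ along a cuspidal representation $\rho$ of $M_Q(\BA)^1$. The spherical Hecke algebra of $M_Q$ is finite over that of $H$. So this component is finite under translation by the center of $M_Q(F_v)$, for almost all $v$. For two places of different residue characteristics, these centers generate a dense subgroup of $A$. Hence the component is an exponential polynomial on $A$. Looking at leading terms, we see that $\rho_\lambda$ has parameter $c$ for every exponent $\lambda$ that occurs. If no cuspidal component occurs for any proper $Q$, then $\Phi$ is cuspidal, by induction on $Q$.

For the groups in question, the transfer of $\rho_\lambda$ to the general linear group is an isobaric sum containing $\rho_1\boxplus\rho_1^\vee$ for some cuspidal $\rho_1$. Here we use \cite{Ar} for a symplectic factor of $M_Q$, and the adjoint lift from $\GL_2$ in the case of $\G_2$. The cuspidal summands of an isobaric sum are determined by its Satake parameters \cite{JS1}. Neither $\Pi$ nor $\tau$ contains such a pair. This proves (1).

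In (2), the only possibility is $M_Q=\GL_2\times\Sp_6$ and $\rho_\lambda=\tau\nu^{\pm1/2}\otimes\Sigma$, with $\Sigma\subset L^2_\Pi$. By the geometric lemma, the $\GL_2$-factors in the Jacquet module of $I_v$ are $\mu^{\pm1}(\det)$ and the products of two of the characters $\mu^{\pm1}\nu^{-1/2}$, $\chi_i^{\pm1}$. Their central exponents are less than $1$, so $\tau\nu^{1/2}$ does not occur. Thus $\Phi_Q$ is an automorphic form with negative exponent, and the other proper constant terms vanish.

Let $\mathfrak a$ be the annihilator of $\Phi_Q$ in the center $\mathfrak z$ of the enveloping algebra. It has finite codimension, and $\mathfrak a\Phi$ consists of cusp forms in $L^2_\Psi$, on which $\mathfrak z$ acts by a character. So $\Phi$ is $\mathfrak z$-finite. It is square integrable by Langlands' criterion \cite[I.4.11]{MW2}.
\end{proof}

\subsection{A local computation}
For $x\in\mathbb Z^m$, let $Q_x$ be the parabolic subgroup of $\Sp_{2m}$ whose roots are the $\gamma$ with $\gamma(x)\ge0$. Since $R_k$ contains a maximal unipotent subgroup, every $R_k$-orbit in a flag variety contains some $Q_x$. The next lemma is of a type familiar from \cite{GRS4}.

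\begin{lem}\label{local}
Let $v$ be finite and
$I=\eta_1({\det}_{m_1})\times\dots\times\eta_r({\det}_{m_r})\rtimes\rho$,
where the $\eta_i$ are characters and $\rho$ is a representation of a group of rank $n\in\{0,1\}$. All data may be genuine. Put $k=r+n$. Then
\[
\FJ_{k,a}(I)\cong W_a(\rho)\otimes\Big(\eta_1\gamma_{\psi_a}^{-1}({\det}_{m_1-1})\times\dots\times\eta_r\gamma_{\psi_a}^{-1}({\det}_{m_r-1})\rtimes1\Big).
\]
Here $W_a(\rho)$ is the $\psi_a$-Whittaker quotient of $\rho$ if $n=1$, and is $\BC$ if $n=0$.
\end{lem}

\begin{proof}
Filter $I$ by $R_k$-orbits. They are represented by the $Q_x$ for which $|x_j|=r+1-i$ for $m_i$ indices $j$, and $x_j=0$ for $n$ indices. A root group contained in $Q_x$ acts trivially on the inducing representation, unless its root is $\pm2\ve_j$ with $x_j=0$. By \eqref{roots}, an orbit can therefore contribute only if $x_1<\dots<x_k\le0$. This forces $x_p=-(r+1-p)$ for $p\le k$. We may take the other $x_j$ positive and decreasing, so a single orbit is left.

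Its stabilizer is $Q'\ltimes(U_k\cap Q_x)$, where $Q'\subset\Sp_{2m-2k}$ is parabolic with Levi factor $\prod\GL_{m_i-1}$. The roots of $U_k\cap Q_x$ are the $\ve_p+\ve_j$ with $p\le k<j$ and $x_p+x_j\ge0$, together with $2\ve_k$ if $n=1$. The roots $\ve_k+\ve_j$ span a Lagrangian subspace, and the coinvariants of $\ov\omega_{k,a}$ under it are the character $\gamma_{\psi_a}^{-1}\nu^{1/2}$. The root $2\ve_k$ produces $W_a(\rho)$.

It remains to compare moduli on $\GL_{m_i-1}$. The modulus of $(U_k\cap Q_x)\backslash U_k$ is $\nu^{-(k-i+1)}$, and $\delta_{Q_x}^{1/2}\delta_{Q'}^{-1/2}=\nu^{k-i+1/2}$. Their product with $\nu^{1/2}$ is trivial.
\end{proof}

\subsection{Two residual representations}

\begin{prop}\label{residual}
Suppose that $L(\half,\Pi\times\tau)\ne0$.

{\rm(1)} Let $\Sigma\subset L^2_\Pi$ be irreducible. The Eisenstein series on $\Sp_{10}$ induced from $\tau\nu^s\otimes\Sigma$ has a simple pole at $s=\half$. Its residues span a discrete representation isomorphic to $\otimes_v\LQ(\Sigma_v)$.

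{\rm(2)} Let $\sigma$ be cuspidal in the packet of $\tau$, with a nonzero $\psi_b$-Whittaker coefficient. There is an irreducible genuine discrete representation $\CR$ of $\Mp_{20}(\BA)$ with parameter $(\tau\boxtimes S_3)\boxplus(\Pi\boxtimes S_2)$ which has a nonzero Fourier coefficient attached to $[9,9]\oplus[2]_b$.
\end{prop}

\begin{proof}
We begin locally. Write $\tau_v\nu^{1/2}\rtimes\Sigma_v$ and $\tau_v\nu\times\Pi_v\nu^{1/2}\rtimes\sigma_v$ as induced from essentially tempered representations. The exponents of the general linear factors can be taken positive, and two of them in increasing order differ by less than $1$. The normalized operator exchanging two such factors is holomorphic and bijective \cite[I.6.3]{MW1}. So both representations are isomorphic to standard modules.

Each rank one factor of the intertwining operators below is either such an exchange or an absolutely convergent integral. Hence the normalized local operators are holomorphic at the points considered. The one changing all signs is nonzero, because the long operator of the standard module factors through it.

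(1) The representation $\Sigma$ is cuspidal by Lemma \ref{hecke}. Up to $\epsilon$-factors, the global normalizing factor is
\[
\frac{L(s,\tau\times\Pi)\,\zeta(2s)}{L(s+1,\tau\times\Pi)\,\zeta(2s+1)},
\]
which has a simple pole at $\half$. The residues have a negative exponent, so they are square integrable. They form a nonzero semisimple quotient of a tensor product of standard modules, and this can only be $\otimes\LQ(\Sigma_v)$.

(2) Put $\Pi_0=\tau$. Consider the Eisenstein series induced from $\Pi_0\nu^{s_0}\otimes\dots\otimes\Pi_r\nu^{s_r}\otimes\sigma$, twisted by $\gamma_\psi$, near $\lambda=(1,\half,\dots,\half)$. By the constant term formula (see \cite{Ga} for covers), the normalizing factor of a Weyl element contains
\begin{equation}\label{factor}
\frac{L(s_i,\Pi_i\times\tau)\,L(2s_i,\Pi_i,\Sym^2)}{L(s_i+1,\Pi_i\times\tau)\,L(2s_i+1,\Pi_i,\Sym^2)}
\end{equation}
for each $s_i$ whose sign it changes. Its other terms are quotients $L(z,\Pi_i\times\Pi_j)/L(z+1,\Pi_i\times\Pi_j)$ with $z=s_i\pm s_j$ and $i<j$. The $\Pi_i$ are distinct, so these quotients are holomorphic at $\lambda$, and nonzero there for $z=s_i+s_j$. The factor \eqref{factor} has a simple pole at $s_i=\lambda_i$. For $i=0$ it comes from $L(s_0,\tau\times\tau)$. For $i>0$ it comes from the symmetric square, since $L(\half,\Pi_i\times\tau)\ne0$.

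So $\prod(s_i-\lambda_i)$ times the Eisenstein series is holomorphic at $\lambda$. Only the Weyl elements changing all signs survive in the constant terms of its value, and the shortest of them contributes a nonzero operator. All exponents are negative. As in (1), the values span an irreducible discrete representation $\CR$, which has the stated parameter.

The constant term of $\CR$ along $\GL_9\times\Mp_2$ consists of products of forms in $\sigma$ with Eisenstein series on $\GL_9$. Up to $\gamma_\psi$, the latter are attached to a nonzero subrepresentation of
\[
\Pi_r\nu^{-1/2}\times\dots\times\Pi_1\nu^{-1/2}\times\tau\nu^{-1}.
\]
Their Whittaker coefficient is a product of local Jacquet integrals, divided by the finite nonzero partial $L$-values $L^S(1,\Pi_i\times\Pi_j)$, $0<i<j$, and $L^S(\frac32,\Pi_i\times\tau)$, $i>0$. Each local component of the displayed representation is isomorphic to a standard module, so it embeds in its Whittaker model \cite{JS2,Ja}. Thus the Whittaker coefficient does not vanish on our subrepresentation.

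Therefore $\CR$ has a nonzero coefficient along the maximal unipotent subgroup, for a character which is generic on $\GL_9$ and is $\psi_b$ on $\Mp_2$. The corresponding nilpotent element is $[9,9]\oplus[2]_b$. Now apply (F1).
\end{proof}

\begin{lem}\label{unfold}
Let $E(s)$ be an Eisenstein series as in Proposition \ref{residual}(1). If $\CP$ vanishes on $\Sigma\otimes\sigma$, then $\CP(E(s),f,\phi)=0$ for all $f\in\sigma$ and all $\phi$. The same holds for the residues of $E(s)$.
\end{lem}

\begin{proof}
Since $f$ decreases rapidly, the period is meromorphic in $s$ and commutes with taking residues. For $\mathrm{Re}(s)$ large, unfold it over the $R_4(F)$-orbits of isotropic planes. These are represented by the $Q_x$ for which $x\in\mathbb Z^5$ has two entries $\pm1$ and three zeros.

Integrate first over $[U_4^0\cap Q_x]$. By \eqref{roots}, the result is zero unless $x_1\le x_2\le x_3\le x_4\le0$. Two orbits remain.

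For $x=(-1,0,0,0,1)$, the root $\ve_1+\ve_5$ is a root of the factor $\GL_2$ of $Q_x$. It lies in $U_4^0$, and the character is trivial on it. This orbit contributes zero because $\tau$ is cuspidal.

For $x=(-1,-1,0,0,0)$, the group $R_4\cap Q_x$ is the product of the root group of $\ve_1-\ve_2$ and the subgroup $R_2$ of the factor $\Sp_6$. The inner integral over $[R_4\cap Q_x]$ is a period on $\Sigma\otimes\sigma$, so it vanishes.
\end{proof}

\subsection{The local Arthur packets}
Suppose that $\tau_v$ is square integrable. For finite $v$, put $\tau_v^\sharp=\tau_v\otimes S_2$, where $S_2$ is now a representation of the Deligne $\SL_2$. For real $v$, let $D_j$ be the parameter induced from $(z/|z|)^j$. Then $\tau_v=D_k$ with $k\ge1$ odd, and we put $\tau_v^\sharp=D_{k+1}\oplus D_{k-1}$.

\begin{lem}\label{apacket}
Let $\CE_v$ be a member of the Arthur packet of $\Psi_v$ which is not of the form $\LQ(\Sigma_v)$. Then $\tau_v$ is square integrable, and $\CE_v$ lies in the packet of the generic parameter $\tau_v^\sharp\oplus\Pi_v$. Moreover, $\epsilon(\half,\tau_v^\sharp\otimes\tau_v)=-1$.
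\end{lem}

\begin{proof}
The summands of $\Psi_v$ which are non-unitary or not of good parity split off by an irreducible parabolic induction \cite{Mo,MR1,MR2}. For non-unitary summands at a real place this follows from \cite{SV} and \cite[I.9]{MW1}, since the real parts of their infinitesimal characters lie outside $\half\mathbb Z$. If $\tau_v=\mu\oplus\mu^{-1}$, all of $\tau_v\boxtimes S_2$ splits off. The members of the packet are then the representations $\mu(\det_2)\rtimes\Sigma_v=\LQ(\Sigma_v)$. So $\tau_v$ is square integrable, and we may assume that $\Pi_v$ is tempered and of good parity.

Case (1), $v$ is finite. By \cite{HLLZ}, the $L$-parameter of $\CE_v$ lies above $\tau_v\nu^{1/2}\oplus\Pi_v\oplus\tau_v\nu^{-1/2}$ in the closure order. Its multisegment is thus obtained by repeatedly replacing two linked segments by their union and intersection. The centers of linked segments differ by at least $1$, so the only linked pair is $\tau_v\nu^{\pm1/2}$. Replacing it gives $\tau_v^\sharp\oplus\Pi_v$, which has no linked pair.

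If $\tau_v$ is supercuspidal, the orthogonal representation $\tau_v\otimes\tau_v$ has trivial determinant and contains the trivial character once. Hence $\epsilon(\half,\tau_v\otimes\tau_v\otimes S_2)=-1$. Otherwise $\tau_v^\sharp\otimes\tau_v=S_4\oplus S_2\oplus S_2$, whose root number is also $-1$.

Case (2), $v$ is real. By \cite{MR1,MR2}, the packet is obtained by cohomological induction from groups $\mathrm U(p,q)\times\mathrm U(1)^l\times\Sp_{2n}(\mathbb R)$ with $p+q=2$. One induces a character of the unitary factors, tensored with a tempered representation of infinitesimal character zero. The factor $\mathrm U(p,q)$ carries the infinitesimal character $(\frac{k+1}2,\frac{k-1}2)$, and all other entries are integers. So the induction is in the weakly good range, where it takes a Langlands quotient to the corresponding Langlands quotient or to zero. For $p=q=1$, the character is the Langlands quotient of a principal series, and we get some $\LQ(\Sigma_v)$ or zero. For $pq=0$, we get a tempered representation with parameter $\tau_v^\sharp\oplus\Pi_v$ or zero.

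Finally, $\tau_v^\sharp\otimes\tau_v=D_{2k+1}\oplus D_{2k-1}\oplus D_1\oplus D_1$ and $\epsilon(\half,D_j)=i^{j+1}$. The root number is $i^{4k+6}=-1$.
\end{proof}

\section{A non-vanishing theorem for $\Sp_6$}

\begin{thm}\label{sp6}
Suppose that $L(\half,\Pi\times\tau)\ne0$. Then $\sigma=\sigma(\Pi,\tau)$ is cuspidal, and $\CP$ is nonzero on $\Sigma\otimes\sigma$ for some irreducible $\Sigma\subset L^2_\Pi$.
\end{thm}

\begin{proof}
Each $L(s,\Pi_i\times\tau)$ is entire and nonzero at $\half$, so $\epsilon(\half,\Pi_i\times\tau)=1$. Hence $\prod\epsilon_v=\epsilon(\half,\tau)$, and $\sigma$ is cuspidal. Choose $b$ such that $\sigma$ has a nonzero $\psi_b$-Whittaker coefficient, and let $\CR$ be given by Proposition \ref{residual}(2).

Step (1), $\CR$ has a nonzero coefficient attached to $[10]_1\oplus[8]_{-1}\oplus[2]_b$.

Write the space of the two odd blocks as $X_9\otimes X_2$, with $X_9$ orthogonal and $X_2$ symplectic. By (F2), $\CR$ has a nonzero coefficient attached to $\xi\oplus[2]_b$, where $\xi=y\otimes1+1\otimes y'$ and $y,y'$ are regular nilpotent. By the Clebsch-Gordan rule, $\xi=[10]_a\oplus[8]_{a'}$ for some $a,a'$. The form $q_\xi$ has rank $16$. The subspace $X_9\otimes\ker y'$ is totally isotropic for it, has dimension $9$, and meets the radical in a line. So $q_\xi$ is split, and we may take $a'=-a$.

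By (F3), $\FJ_{5,a}(\CR)\ne0$. For almost all $v$, comparison of Satake parameters shows that $\CR_v$ is a subquotient of
\[
\mu\gamma_\psi({\det}_3)\times\chi_1\gamma_\psi({\det}_2)\times\chi_2\gamma_\psi({\det}_2)\times\chi_3\gamma_\psi({\det}_2)\rtimes\omega_\psi^+ .
\]
By Lemma \ref{local}, $W_a(\omega_\psi^+)\ne0$ for almost all $v$. Hence $a$ is a square, and we may take $a=1$.

Step (2), $\CP$ is nonzero on $\CE\otimes\sigma$ for some irreducible $\CE\subset L^2_\Psi$.

By Lemma \ref{local}, $\FJ_{5,1}(\CR_v)$ is a subquotient of $I_v$ for almost all $v$. So the $K_\infty$-isotypic components of the functions in $\FJ_{5,1}(\CR)$ satisfy the hypotheses of Lemma \ref{hecke}(2), and they lie in $L^2_\Psi$. By Step (1) and (F3), one of them has a nonzero coefficient attached to $[8]_{-1}\oplus[2]_b$. Hence so does some irreducible $\CE'\subset L^2_\Psi$.

By (F3) again, $\FJ_{4,-1}(\CE')$ has a nonzero $\psi_b$-Whittaker coefficient. Lemma \ref{local} gives $\FJ_{4,-1}(I_v)=\mu\gamma_\psi\rtimes1$. So the functions in $\FJ_{4,-1}(\CE')$ have parameter $\tau$, and they are cuspidal by Lemma \ref{hecke}(1). The only member of the packet of $\tau$ with a $\psi_b$-Whittaker model is $\sigma$. Thus $\FJ_{4,-1}(\CE')$ is not orthogonal to $\sigma$.

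Now take complex conjugates. Up to conjugation by a rational diagonal matrix commuting with the Jacobi group, $\ov\omega_{4,-1}$ is $\omega_{4,1}$. So $\CE=\ov{\CE'}$ has the required property.

Step (3), every $\CE_v$ is of the form $\LQ(\Sigma_v)$.

Suppose this fails at $v$. By Lemma \ref{apacket}, $\tau_v$ is square integrable and $\CE_v$ has the generic parameter $\tau_v^\sharp\oplus\Pi_v$. By Step (2), it has a Fourier-Jacobi model with $\sigma_v^{\epsilon_v}$. Then (G1) gives
\[
\epsilon_v=\epsilon\big(\half,(\tau_v^\sharp\oplus\Pi_v\oplus1)\otimes\tau_v\big)=-\epsilon_v,
\]
a contradiction.

Step (4), $\Sigma=\otimes\Sigma_v$ is automorphic and has a nonzero period.

The sign character of $\Psi$ is trivial, since all $\epsilon(\half,\Pi_i\times\tau)$ are $1$. Restrict the multiplicity formula for $\CE$ to the component group of $\Pi$. We find that the product of the characters of the $\Sigma_v$ is trivial, so $\Sigma$ occurs in $L^2_\Pi$.

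By Proposition \ref{residual}(1), the residues of the Eisenstein series induced from $\tau\nu^s\otimes\Sigma$ span a representation isomorphic to $\CE$. Each $\LQ(\Sigma_v)$ occurs once in its Arthur packet, so $\CE$ has multiplicity one in the discrete spectrum. Hence $\CE$ is this space of residues. By Step (2) and Lemma \ref{unfold}, $\CP$ is nonzero on $\Sigma\otimes\sigma$.
\end{proof}

\section{The group $\G_2$}

\subsection{The minimal representation}
Let $\BO$ be an octonion algebra over $F$, and put $G^\BO=\mathrm{Aut}(\BO)$. This group is split at all finite places. It is $\G_2$ if $\BO$ is split, and is anisotropic otherwise. There is a dual pair $G^\BO\times\PGSp_6$ in an adjoint group $\mathbf G$ of type $E_7$, and $\mathbf G(\BA)$ has an automorphic minimal representation $\CM$ (see \cite{GRS1,GS2}). For $\vartheta\in\CM$ and a cusp form $\varphi$ on $G^\BO(\BA)$, put
\[
\vartheta(\varphi)(h)=\int_{[G^\BO]}\vartheta(g,h)\varphi(g)\,dg .
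\]
As $\varphi$ runs over $\pi$, these functions span $\Theta(\pi)$. Lifts in the other direction are defined in the same way. The two spherical Hecke algebras act compatibly on $\CM$ \cite{SW}. So lifts in both directions have parameters, and these correspond under $\G_2(\BC)\subset\Spin_7(\BC)$.

Let $\mathbf N$ be the Heisenberg unipotent radical of $\mathbf G$ whose center $\mathbf Z$ is the center of $U_1\subset\Sp_6$. The derived group of its Levi factor is covered by $\Spin(Y_5\oplus Y_7)$, where $\Spin(Y_5)=\Sp_4=\Sp(W)$ and $Y_7$ is the space of trace zero octonions. The half-spin representation $\mathbf N/\mathbf Z$ is $W\otimes\BO$, and $U_1/\mathbf Z=W\otimes1$. Using the invariant pairing, we label the characters of $[\mathbf N]$ by $\xi\in W\otimes\BO$. We write $\vartheta_\xi$ for the corresponding Fourier coefficient. Let $\Omega$ be the variety of nonzero pure spinors. We need two properties \cite{MS,GRS1,GS1}.
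\begin{itemize}
\item[(M1)] The constant term of $\vartheta$ along $\mathbf Z$ is $\vartheta_0+\sum_{\xi\in\Omega(F)}\vartheta_\xi$. For each $\xi\in\Omega(F)$, the map $\vartheta\mapsto\vartheta_\xi(1)$ is nonzero.
\item[(M2)] The function $\vartheta_\xi$ is left invariant under the adelic points of the stabilizer of $\xi$ in $\Spin(Y_5\oplus Y_7)$.
\end{itemize}
For (M2), note that the stabilizer is $\SL_6\ltimes\mathbb G_a^{15}$. At a finite place, its points form a perfect group acting on a one-dimensional twisted Jacquet module. The assertion follows by strong approximation.

\subsection{Orbits of pure spinors}
The character $\psi(u_{1,2})$ of $U_1$ corresponds to a nonzero vector $e\in W$. Its stabilizer $\sJ$ in $\Sp(W)$ is the Jacobi group, and $R_2=U_1\rtimes\sJ$. Let $t:W\otimes\BO\to W$ be induced by the trace of $\BO$. A character $\xi$ restricts to $\psi(u_{1,2})$ on $U_1$ exactly when $t(\xi)=e$. Put
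\[
\Omega_e=\{\xi\in\Omega(F):t(\xi)=e\}.
\]

\begin{lem}\label{orbits}
If $\BO$ is not split, then $\Omega(F)$ is empty. If $\BO$ is split, then $\Omega_e=\Omega'\sqcup\Omega''$, where both parts are stable under $\G_2(F)\times\sJ(F)$ and:
\begin{enumerate}
\item the center of $\sJ$ fixes every element of $\Omega''$;
\item $\Omega'$ is a single $\G_2(F)$-orbit, and contains an element $\xi_0$ with stabilizer $V_1$;
\item there is an $F$-isomorphism $\iota:\sJ\to J/V_1$ such that $(\iota(j),j)$ fixes $\xi_0$ for all $j$.
\end{enumerate}
\end{lem}

\begin{proof}
The annihilator $\Lambda$ of a pure spinor $\xi$ is a maximal isotropic subspace of $Y_5\oplus Y_7$. Its projection to $Y_5$ is $(\Lambda\cap Y_5)^\perp$, so
\[
\dim\Lambda\cap Y_7=1+\dim\Lambda\cap Y_5 .
\]
Thus $\Omega(F)\ne\emptyset$ forces $Y_7$ to be isotropic, and $\BO$ to be split. Let $\Omega''\subset\Omega_e$ be defined by $\Lambda\cap Y_5\neq0$, and let $\Omega'$ be its complement.

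Let $\xi\in\Omega''$ and $0\ne y\in\Lambda\cap Y_5$. Clifford multiplication by $y$ acts on the factor $W$, and its kernel is a Lagrangian plane $W_y$. So $\xi\in W_y\otimes\BO$. Then $e=t(\xi)\in W_y$, whence $W_y\subset e^\perp$. The center of $\sJ$ consists of the transvections along $e$, which fix $e^\perp$. This proves (1).

Let $\xi\in\Omega'$. Then $\ell=\Lambda\cap Y_7$ is an isotropic line. The group $\G_2(F)$ is transitive on such lines. So we may assume that $\ell$ is the highest weight line, whose stabilizer is $P$. Now $\xi\in W\otimes S$, where $S=\{z\in\BO:\ell z=0\}$ is the $4$-dimensional spin representation of $\Spin(\ell^\perp/\ell)$.

The space $\Lambda/\ell$ is the graph of an anti-isometry $Y_5\to\ell^\perp/\ell$. Hence $\xi$, viewed as a map $S^*\to W$, intertwines the two Clifford actions up to sign. It is therefore a symplectic similitude. The pure spinors with $\Lambda\cap Y_7=\ell$ form a nonempty $\GSp(W)$-stable set, so all similitudes occur. Let $t_S\in S^*$ be the restriction of the trace. The elements of $\Omega'$ over $\ell$ are then the rational similitudes with $\xi(t_S)=e$.

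The weights of $S$ are $0,\alpha,\alpha+\beta,2\alpha+\beta$. The space $S$ is totally isotropic, while the vector of weight zero in $Y_7$ is not isotropic. So the vector of weight zero in $S$ has nonzero trace, and $t_S\ne0$. The similitudes above thus form a trivial torsor under the stabilizer $P'$ of $t_S$ in $\GSp(S^*)$, a connected group of dimension $7$.

The action of $P$ on $S$ gives a homomorphism $P\to P'$. The group $M$ acts faithfully, by $1\oplus\mathrm{std}\oplus\det$, with similitude character $\det$. The group $V_1$ acts trivially, since its roots are not differences of weights of $S$. The center of the Heisenberg group $V/V_1$ is the root group of $2\alpha+\beta$, and it moves the vector of weight zero. So the kernel is $V_1$. As $\dim P/V_1=7$, we get $P/V_1\cong P'$, and this proves (2). Under this isomorphism $J/V_1$ is the stabilizer of $t_S$ in $\Sp(S^*)$. Transport of structure by $\xi_0$ gives (3).
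\end{proof}

Every $F$-automorphism of $J/V_1$ is induced by an element of $P(F)$. So changing the identification of $J/V_1$ with the Jacobi group only replaces $\varphi$ in \eqref{period} by a right translate, up to a constant. We use the identification $\iota$.

\subsection{Comparison of periods}

\begin{thm}\label{transfer}
Let $\varphi$ be a cusp form on $G^\BO(\BA)$ and $f$ a genuine cusp form on $\Mp_2(\BA)$. If $\BO$ is not split, then $\CP(\vartheta(\varphi),f,\phi)=0$. If $\BO$ is split, then
\begin{equation}\label{identity}
\CP(\vartheta(\varphi),f,\phi)=\int_{V_1(\BA)\backslash\G_2(\BA)}\vartheta_{\xi_0}(g)\,\CP(g\varphi,f,\phi)\,dg,
\end{equation}
and the integral converges absolutely. For cuspidal representations $\pi$ of $\G_2(\BA)$ and $\sigma$ of $\Mp_2(\BA)$, the period is nonzero on $\pi\otimes\sigma$ if and only if it is nonzero on $\Theta(\pi)|_{\Sp_6}\otimes\sigma$.
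\end{thm}

\begin{proof}
By (M1),
\[
\CP(\vartheta(\varphi),f,\phi)=\int_{[\sJ]}\int_{[G^\BO]}\sum_{\xi\in\Omega_e}\vartheta_\xi(g,j)\,\varphi(g)\,f(j)\ov{\theta_\phi(j)}\,dg\,dj .
\]
Integration by parts shows that $\sum_\xi|\vartheta_\xi|$ has moderate growth. Since $\varphi$ and $f$ decrease rapidly, the expression converges absolutely. If $\BO$ is not split, the sum is empty.

Let $\BO$ be split. By (M2) and Lemma \ref{orbits}(1), the sum over $\Omega''$ is invariant under the center of $\sJ(\BA)$. This center acts on $\theta_\phi$ by $\psi$, so that part contributes zero. The sum over $\Omega'$ unfolds, and the inner integral becomes
\[
\int_{V_1(\BA)\backslash\G_2(\BA)}\vartheta_{\xi_0}(g,j)\,\varphi^{V_1}(g)\,dg,\qquad
\varphi^{V_1}(g)=\int_{[V_1]}\varphi(ug)\,du .
\]
Substitute $g\mapsto\iota(j)g$. This preserves the measure, because $J$ acts on $V_1$ with determinant one. By (M2) and Lemma \ref{orbits}(3), $\vartheta_{\xi_0}(\iota(j)g,j)=\vartheta_{\xi_0}(g,1)$. Fubini's theorem now gives \eqref{identity}.

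If the period vanishes on $\pi\otimes\sigma$, then by \eqref{identity} it vanishes on $\Theta(\pi)|_{\Sp_6}\otimes\sigma$. Conversely, suppose that the left side of \eqref{identity} vanishes for all $\vartheta$. Choose $\vartheta$ with $\vartheta_{\xi_0}(1)\ne0$, and let $\kappa(g)$ be the integrand, which is continuous and integrable. Translating $\vartheta$ by $n\in\mathbf N(\BA)$ gives
\[
\int_{V_1(\BA)\backslash\G_2(\BA)}\kappa(g)\,\psi(\pair{g^{-1}\xi_0,n})\,dg=0\qquad\text{for all }n .
\]
So the image of the finite measure $\kappa(g)\,dg$ under $g\mapsto g^{-1}\xi_0$ has zero Fourier transform. This map is continuous and injective, hence $\kappa=0$. Evaluating at $g=1$ gives $\CP(\varphi,f,\phi)=0$.
\end{proof}

\section{The central value criterion for $\G_2$}

We need two results on $\PGSp_6$. Let $L^2_\Pi(\PGSp_6)$ be the part of its discrete spectrum which lies over $L^2_\Pi$.
\begin{itemize}
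\item[(P1)] Any two irreducible summands of $L^2_\Pi(\PGSp_6)$ become nearly equivalent after one of them is twisted by a quadratic idele class character of the similitude. This follows from \cite[Theorem 1.1]{Xu}.
\item[(P2)] If the partial Spin $L$-function of a cuspidal representation of $\PGSp_6(\BA)$ has a pole at $s=1$, then its theta lift to $G^\BO$ is nonzero for some $\BO$ \cite[Theorem 1.1 and its proof]{GS2}.
\end{itemize}

\begin{thm}\label{main}
Let $\Pi$ be elliptic, and let $\sigma$ be a cuspidal member of the packet of $\tau$.
\begin{enumerate}
\item Let $\pi'$ be any cuspidal representation of $\G_2(\BA)$ with weak transfer $\Pi$. If $\CP$ is nonzero on $\pi'\otimes\sigma$, then $L(\half,\Pi\times\tau)\ne0$ and $\sigma\cong\sigma(\Pi,\tau)$.
\item Suppose that $\Pi$ is the transfer of a globally generic cuspidal representation $\pi$ of $\G_2(\BA)$, and that $L(\half,\Pi\times\tau)\ne0$. Then $\sigma(\Pi,\tau)$ is cuspidal, and $\CP$ is nonzero on $\pi'\otimes\sigma(\Pi,\tau)$ for some cuspidal $\pi'$ nearly equivalent to $\pi$.
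\end{enumerate}
\end{thm}

\begin{proof}
For (1), Theorem \ref{transfer} shows that $\CP$ is nonzero on $\Theta(\pi')|_{\Sp_6}\otimes\sigma$. The functions in $\Theta(\pi')|_{\Sp_6}$ have parameter $\Pi$. By Lemma \ref{hecke}(1) they are cuspidal, so they lie in $L^2_\Pi$. Hence $\CP$ is nonzero on $\Sigma\otimes\sigma$ for some irreducible $\Sigma\subset L^2_\Pi$. Now (G2) gives the non-vanishing of the central value, and (G1) identifies $\sigma$.

For (2), put $\sigma=\sigma(\Pi,\tau)$ and take $\Sigma$ as in Theorem \ref{sp6}.

Step (1), we extend $\Sigma$ to $\PGSp_6$.

Since $\pi$ is generic, $\Theta(\pi)\ne0$ by \cite{GRS2}. As above, $\Theta(\pi)$ is cuspidal and lies in $L^2_\Pi(\PGSp_6)$. In particular, $L^2_\Pi$ has trivial central character. Let $Z$ be the center of $\GSp_6$, and put $G^+=Z(\BA)\GSp_6(F)\Sp_6(\BA)$. Restriction of functions identifies $L^2_\Pi(\PGSp_6)$ with the representation induced from $L^2_\Pi$ on $G^+$.

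Let $\Sigma^+\subset L^2_\Pi$ be the closed span of the $\GSp_6(F)$-conjugates of $\Sigma$. It is stable under $G^+$. Choose an irreducible summand $\widetilde\Sigma$ of the representation induced from $\Sigma^+$. Its forms restrict to elements of $\Sigma^+$, and this remains true after a quadratic twist. By (P1), we may therefore assume that $\widetilde\Sigma$ is nearly equivalent to the constituents of $\Theta(\pi)$.

Step (2), we lift $\widetilde\Sigma$ to a form of $\G_2$.

We have $L^S(s,\widetilde\Sigma,\mathrm{Spin})=\zeta^S(s)L^S(s,\Pi)$, and $L^S(s,\Pi)$ does not vanish at $s=1$. So this function has a pole at $s=1$. The same holds for the complex conjugate of $\widetilde\Sigma$. By (P2), there is an octonion algebra $\BO$ for which
\[
g\longmapsto\int_{[\PGSp_6]}\vartheta(g,h)\ov{\Phi(h)}\,dh
\]
is nonzero on $[G^\BO]$, for some $\vartheta\in\CM$ and $\Phi\in\widetilde\Sigma$. This function has the Satake parameters of $\pi$. It is cuspidal, by Lemma \ref{hecke}(1) if $\BO$ is split, and trivially otherwise. So it pairs non-trivially with a form in a cuspidal representation $\pi'$ of $G^\BO(\BA)$ having these Satake parameters. By Fubini's theorem, $\Theta(\pi')$ is not orthogonal to $\widetilde\Sigma$.

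Step (3), $\BO$ is split and $\pi'$ has a nonzero period.

The inner product of two forms on $[\PGSp_6]$ is the integral, over $G^+\backslash\GSp_6(\BA)$, of the inner products on $[\Sp_6]$ of their translates. Hence $\mathcal V=\Theta(\pi')|_{\Sp_6}$ is not orthogonal to $\Sigma^+$. The space $\mathcal V$ is stable under conjugation by $\GSp_6(F)$, so it is not orthogonal to $\Sigma$. It is a module for the global Hecke algebra, contained in the multiplicity free space $L^2_\Pi$. It therefore contains the $K$-finite vectors of $\Sigma$. By continuity of the period, $\CP$ is nonzero on $\mathcal V\otimes\sigma$.

By Theorem \ref{transfer}, $\BO$ is split and $\CP$ is nonzero on $\pi'\otimes\sigma$.
\end{proof}

\begin{rmk}
Genericity of $\pi$ was used only to know that $\Theta(\pi)\ne0$. By Theorem \ref{transfer}, this also holds when $\pi$ has a nonzero period against some genuine cuspidal representation of $\Mp_2(\BA)$. Thus Theorem A is valid for such $\pi$ as well, provided that its transfer is elliptic. \qed
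\end{rmk}

\end{document}
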